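# Sharp Liouville theorems for the fractional $p$-Laplacian and its heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s\le1$ and $1<p<\infty$. We prove that $(-\Delta_p)^su=u^q$ has no nontrivial nonnegative weak solution in $\mathbb R^N$ in the whole Sobolev-subcritical range $p-1<q<p^*-1$. If also $q>1$, we prove the same for entire solutions of $u_t+(-\Delta_p)^su=u^q$, and deduce a universal type I blow-up estimate. This includes the fractional heat equation and the parabolic $p$-Laplace equation. The proofs rest on a finite-step form of the Steiner-symmetrization pressure inequality of Lu and Zhang, which needs no regularity of solutions.

## 1. Introduction

Let $N\ge1$, $0<s\le1$ and $1<p<\infty$. Write $\mathcal L=(-\Delta_p)^s$, which is $-\Delta_p$ when $s=1$. Put $p^*=Np/(N-sp)$ if $sp<N$, and $p^*=\infty$ otherwise. We study nonnegative solutions of

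$$\mathcal Lu=u^q \tag{E}$$

and

$$u_t+\mathcal Lu=u^q. \tag{P}$$

### Previous results

For (E), nonexistence in the range $p-1<q<p^*-1$ is known when the operator is local or linear. It is due to Gidas and Spruck [GS] for the Laplacian and to Serrin and Zou [SZ] for $s=1$. For $p=2$ and $s<1$, see Chen, Li and Li [CLL]. These proofs use differential identities or the Kelvin transform, and neither is available when $s<1$ and $p\ne2$.

In that case the best results, by Del Pezzo and Quaas [DQ] and Liu [Li], stop at the Serrin exponent $N(p-1)/(N-sp)$; see also [DPQ]. They concern supersolutions, which do exist above that exponent. Xu and Yang [XY] prove radial symmetry for $p\le2$ under a decay condition. Subcritical nonexistence has been assumed as a hypothesis in work on a priori bounds [DJKT].

For (P), the sharp Liouville theorem is known for the classical heat equation. Quittner [Q] proved it using the Giga–Kohn monotonicity formula. For other $(s,p)$ there are Fujita-type theorems, covering $q\le1+2s/N$ when $p=2$ [Su] and $q\le p-1+p/N$ when $s=1$, $p>2$ [Ga]. For $p=2$, a monotonicity formula was found for $s=1/2$ in [DSWW], while the type I bound for $s<1$ remains conditional in [MT]. Guo, Ouyang and Xie [GOX] recently obtained the sharp theorem for a different operator, $(\partial_t-\Delta)^s$. To my knowledge, the full range for (P) was open for every $(s,p)\ne(1,2)$ with $sp<N$.

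### New results

Throughout the paper,

$$m=q+1\in(p,p^*),\qquad \beta=\frac{sp}{m-p},\qquad \nu=\beta m-N>0,$$

and $p',m'$ denote conjugate exponents. Weak and strong solutions are defined in Section 2. They are nonnegative by definition.

**Theorem 1.** *Let $p-1<q<p^*-1$. Every weak solution of (E) in $\mathbb R^N$ is zero. More generally, every weak solution of $\mathcal Lu=u^q+g$ in $B_{2R}$ satisfies*

$$\int_{B_R}u^m\le CR^{-\nu}+C\int_{B_{2R}}|g|^{m'},\qquad C=C(N,s,p,q). \tag{1.1}$$

**Theorem 2.** *Let $\max\{1,p-1\}<q<p^*-1$. Every strong solution of (P) in $\mathbb R^N\times\mathbb R$ is zero.*

**Theorem 3.** *Let $q$ be as in Theorem 2 and $-\infty\le t_1<t_2\le\infty$. Let $u$ be a strong solution of (P) in $\mathbb R^N\times(t_1,t_2)$ that is bounded on $\mathbb R^N\times I$ for each compact $I\subset(t_1,t_2)$. Then*

$$\|u(t)\|_\infty\le C(N,s,p,q)\left[(t-t_1)^{-1/(q-1)}+(t_2-t)^{-1/(q-1)}\right].$$

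Theorems 1 and 2 assume no symmetry, decay or global bound. The upper exponent is sharp: at $q=p^*-1<\infty$, the Sobolev extremals give positive stationary solutions (see [BMS] for $s<1$). The condition $q>1$ in Theorem 2 is necessary, because $u'=u^q$ has nontrivial entire solutions when $q\le1$.

### Method

Lu and Zhang [LZ] treat $-\Delta_pu=|x|^au^q$. Their key idea is that continuous Steiner symmetrization yields a directional pressure inequality, whose errors are controlled because level sets have short sections in most directions. It is a nonlinear replacement for the interval-pair inequality of [O, MW].

Their proof differentiates along the symmetrization, and uses $C^1$ regularity and a Pohozaev identity. We instead take a finite step of the symmetrization. Strict convexity shows that the resulting function is close to the original one in a relative sense. This gives an inequality for *all* nonnegative Sobolev functions (Proposition 5), which is why an arbitrary error $g$ is allowed in (1.1).

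For (P) we take $g=-u_t$ and bound the dissipation by a sublinear power of itself. A closing argument of this kind appears in [GOX], where it is based on compactness and a known elliptic theorem.

## 2. Notation and standard facts

Constants $c,C>0$ depend only on $N,s,p,q$ unless indicated. For a small parameter $\delta$, $C_\delta$ denotes a quantity at most $C\delta^{-C}$.

If $s=1$, let $Du=\nabla u$ and $d\mu=dx$. If $s<1$, let

$$Du(x,y)=u(x)-u(y),\qquad d\mu=K(x-y)\,dx\,dy,\qquad K(z)=|z|^{-N-sp},$$

and let $\int_B\cdots d\mu$ mean integration over $B\times B$. With $J(\xi)=|\xi|^{p-2}\xi$, put

$$\mathcal E_B(u)=\int_B|Du|^p\,d\mu,\qquad \mathcal E=\mathcal E_{\mathbb R^N},\qquad \langle\mathcal Lu,\phi\rangle=\int J(Du)\cdot D\phi\,d\mu .$$

Any normalizing constant in $\mathcal L$ can be removed by dilating $x$. Let $\omega(x)=(1+|x|)^{-N-sp}$. The tail of $u$ is $T(u)=\int u^{p-1}\omega$ if $s<1$, and $T(u)=0$ if $s=1$.

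Let $g\in L^{m'}_{\rm loc}(\Omega)$. A *weak solution* of $\mathcal Lu=u^q+g$ in $\Omega$ is a function $u\ge0$ on $\mathbb R^N$, with $u\in W^{s,p}_{\rm loc}(\Omega)$ and $T(u)<\infty$, such that $\langle\mathcal Lu,\phi\rangle=\int(u^q+g)\phi$ for all $\phi\in C_c^\infty(\Omega)$. By density, any $\phi\in W^{s,p}$ with compact support in $\Omega$ is admissible.

A *strong solution* of (P) in $\mathbb R^N\times I$ is a locally bounded $u\ge0$ such that:

- $u_t\in L^2_{\rm loc}(\mathbb R^N\times I)$ and $T(u(\cdot))\in L^2_{\rm loc}(I)$;
- for a.e. $t$, $u(t)$ is a weak solution of $\mathcal Lu=u^q-u_t$ in $\mathbb R^N$.

We use the representative in $C(I;L^2_{\rm loc})$. Both equations are invariant under translations and under

$$u_\lambda(x,t)=\lambda^\beta u(\lambda x,\lambda^{\beta(q-1)}t). \tag{2.1}$$

Fix $\kappa$ with $m<\kappa p<p^*$. We use the following standard facts.

**(F1)** $W^{s,p}$ embeds in $L^r$ for $p\le r<p^*$, on balls and on $\mathbb R^N$. Also $\|f(\cdot+\xi)-f\|_p\le C|\xi|^s\mathcal E(f)^{1/p}$. If $f$ vanishes on half of a cube $Q$ of side $\rho$, then $\int_Q|f|^p\le C\rho^{sp}\mathcal E_Q(f)$.

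**(F2)** $D(f_+)=\vartheta\,Df$ with $0\le\vartheta\le1$. One can take $\vartheta=0$ where $f\le0$ (at both points, if $s<1$).

**(F3)** [Gi, Lemma 6.1] Let $F\ge0$ be bounded on $[a,b]$. Suppose $F(r)\le\alpha F(\rho)+M(\rho-r)^{-k}$ for all $a\le r<\rho\le b$, where $\alpha<1$. Then $F(a)\le C(\alpha,k)M(b-a)^{-k}$.

**(F4)** [BBM] For compactly supported $f\in L^p$, the quantity $(1-\sigma)[f]_{W^{\sigma,p}}^p$ tends to $c(N,p)\int|\nabla f|^p$ as $\sigma\uparrow1$. The limit is $+\infty$ if $f\notin W^{1,p}$.

**(F5)** [Tr, §§2.5.12, 2.7.1] Let $1<n\le n_1<\infty$, $0<\sigma<2$ and $\sigma-N/n>s-N/n_1$. Write $\delta_\xi f=f(\cdot+\xi)-f$. Then

$$\|f\|_{W^{s,n_1}}\le C\Big(\|f\|_n+\sup_{0<|\xi|\le1}|\xi|^{-\sigma}\|\delta_\xi^2f\|_n\Big).$$

## 3. Expanding the level sets

Let $E\subset\mathbb R$ be a finite union of disjoint compact intervals, possibly points. Define $E^\tau$ for $\tau\ge0$ as follows. Each interval keeps its centre while its length grows in proportion to $1+\tau$. When intervals touch, they are replaced by their union and the process continues. Up to reparametrization, $E^\tau_*=(1+\tau)^{-1}E^\tau$ is Brock's continuous Steiner symmetrization [Br]. We need three properties.

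**(a)** $E\subset E^\tau$, and each component $I$ of $E^\tau$ satisfies $|I|=(1+\tau)|I\cap E|$. This is immediate from the construction.

**(b)** If $E\subset F$, then $E^\tau\subset F^\tau$. Indeed, for intervals with centres $c,c'$ and radii $r,r'$, inclusion means $|c-c'|\le r'-r$. This persists when both radii grow by the same factor, and mergers do not change the sets.

**(c)** Let $k\ge0$ be integrable, even, and nonincreasing on $(0,\infty)$. Then $\int_{E_*^\tau}\int_{F_*^\tau}k(x-y)\,dx\,dy$ is nondecreasing in $\tau$. Indeed, between mergers the intervals keep their lengths and all distances between centres decrease. The contribution of a pair of intervals is a convolution of three symmetric decreasing functions, evaluated at that distance.

Now let $v\ge0$ be continuous, piecewise affine and compactly supported in $\mathbb R^N$. Fix $e\in\mathbb S^{N-1}$ and $0<\tau\le1/8$. For $t>0$ put $E_t=\{v\ge t\}$, and define $E_t^\tau$ by expanding on every line parallel to $e$. The construction takes a bounded number of rational operations and comparisons, so it is measurable in $(x,t)$. Put

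$$\hat v=\int_0^\infty\mathbf 1_{E_t^\tau}\,dt,\qquad Ax=x+\tau(x\cdot e)e,\qquad \Delta_e=\tfrac1p\big[\mathcal E(v\circ A^{-1})-\mathcal E(v)\big].$$

By (b), $\{\hat v>t\}\subset E^\tau_t\subset\{\hat v\ge t\}$. Let $\operatorname{Av}$ denote the average over $e$.

**Lemma 4.**

1. *$\hat v\ge v$, $\ \int\hat v^m=(1+\tau)\int v^m$, and $\mathcal E(\hat v)\le\mathcal E(v)+p\Delta_e$.*
2. *$|\Delta_e|\le C\tau\mathcal E(v)$ and $\operatorname{Av}\Delta_e=\tau\big(\frac{N-sp}{Np}+O(\tau)\big)\mathcal E(v)$.*
3. *For each $\ell>0$, the set $Z_t=E_t^\tau\setminus E_t$ splits as $Z_t'\cup Z_t''$ with the following properties. For every segment $S$ parallel to $e$, and every $0<h\le\ell$,*

$$\mathcal H^1(Z_t'\cap S)\le\tau\big(\mathcal H^1(S)+4\ell\big),\qquad |Z_t''|\le4\tau\,|E_t\cap(E_t-he)|.$$

*Proof.* (1) The first two claims follow from (a). For the third, first let $s<1$. For an even integrable kernel $k\ge0$ and $f\ge0$, the layer-cake formula gives

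$$\iint|Df|^pk(x-y)=2p(p-1)\iint_{0<t<t'}(t'-t)^{p-2}\Big[\|k\|_1|\{f\ge t'\}|-\int_{\{f\ge t'\}}\int_{\{f\ge t\}}k(x-y)\Big]dt\,dt'.$$

Take $k=\min\{K\circ A,j\}$ and apply (c) on each pair of lines parallel to $e$. The bracket does not increase when $f=v$ is replaced by $f=\hat v\circ A$. Letting $j\to\infty$ and changing variables gives $\mathcal E(\hat v)\le\mathcal E(v\circ A^{-1})$. The case $s=1$ follows by (F4).

(2) We have $\mathcal E(v\circ A^{-1})=\int a_e|Dv|^p\,d\mu$. For $s<1$, with $\sigma=(x-y)/|x-y|$,

$$a_e=(1+\tau)^2|A\sigma|^{-N-sp}=1+\tau\big(2-(N+sp)(\sigma\cdot e)^2\big)+O(\tau^2).$$

For $s=1$, with $\sigma=\nabla v/|\nabla v|$,

$$a_e=(1+\tau)|A^{-1}\sigma|^p=1+\tau\big(1-p(\sigma\cdot e)^2\big)+O(\tau^2).$$

Now use $\operatorname{Av}(\sigma\cdot e)^2=1/N$.

(3) On each line, let $Z_t'$ be the part of $Z_t$ lying in components of $E_t^\tau$ of length at most $2\ell$. The first bound follows from (a).

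Let $I$ be a longer component. The points $x\in I$ with $x+he\in I$ have measure at least $|I|/2$. Among them, those with $x\notin E_t$ or $x+he\notin E_t$ have measure at most $2\tau|I|\le|I|/4$. Hence

$$|I\setminus E_t|\le\tau|I|\le4\tau\,|I\cap E_t\cap(E_t-he)|.$$

Sum over components and integrate over lines. ∎

## 4. There are no nonnegative approximate solutions

For $0\le v\in W^{s,p}(\mathbb R^N)$ and $\phi\in W^{s,p}(\mathbb R^N)$, define

$$\mathcal N(\phi)=\mathcal E(\phi)+\int|\phi|^m,\qquad \mathcal R(v)=\sup\big\{\langle\mathcal Lv-v^q,\phi\rangle:\ \mathcal N(\phi)\le\mathcal N(v)\big\}.$$

**Proposition 5.** *There is $c>0$ such that $\mathcal R(v)\ge c\,\mathcal N(v)$ for all $0\le v\in W^{s,p}(\mathbb R^N)$.*

*Proof.* For $M\ge1$ we have $\mathcal N(\phi/M)\le\mathcal N(\phi)/M$. Hence $|\langle\mathcal Lv-v^q,\phi\rangle|\le M\mathcal R(v)$ whenever $\mathcal N(\phi)\le M\mathcal N(v)$. The maps $v\mapsto J(Dv)\in L^{p'}(\mu)$ and $v\mapsto v^q\in L^{m'}$ are continuous, so $\mathcal R$ is continuous at each $v\neq0$. By density, it suffices to treat the functions of Section 3.

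Suppose there is a sequence of such functions with $\mathcal R(v_j)/\mathcal N(v_j)\to0$. Drop the index and put $Y=\int v^m$. Testing with $\pm v$ gives $\mathcal E(v)=Y+o(Y)$. Consequently

$$\langle\mathcal Lv,\phi\rangle=\int v^q\phi+o(Y)\qquad\text{whenever }\mathcal N(\phi)\le CY. \tag{4.1}$$

Fix $\eta\in(0,1)$, then $\Lambda\ge2$, then a small $\tau$. Below, $o(Y)$ refers to $j\to\infty$ with these parameters fixed, and is uniform in $e$. The constants $C_\eta$ do not depend on $\Lambda$ or $\tau$.

The natural length at level $t$ is $\lambda(t)=t^{-1/\beta}$. It satisfies $t^p\lambda(t)^{-sp}=t^m$.

**Step 1: long sections are rare.** Fix a radial probability density $k\in C_c^\infty(B_1)$, and let $\pi$ be the law of $|x|$ under $k\,dx$. Let $k_t$ be $k$ rescaled to a probability density at scale $\Lambda\lambda(t)$. Put

$$P_e=\int_0^\infty t^q\int_0^1\big|E_t\cap\big(E_t-r\Lambda\lambda(t)e\big)\big|\,d\pi(r)\,dt,\qquad \phi=\int_0^\infty\mathbf 1_{E_t}*k_t\,dt .$$

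Since $v\ge t$ on $E_t$,

$$\operatorname{Av}P_e=\int_0^\infty t^q\int_{E_t}\mathbf 1_{E_t}*k_t\,dx\,dt\le\int v^q\phi .$$

Let $\mathcal M$ be the Hardy–Littlewood maximal operator. For $f\ge0$,

$$\int f\phi\le C\int_0^\infty\!\!\int_{E_t}\mathcal Mf\,dx\,dt=C\int v\,\mathcal Mf.$$

By duality, $\|\phi\|_r\le C\|v\|_r$ for $r=p,m$. We claim that

$$\mathcal E(\phi)\le C\Lambda^{-sp}Y. \tag{4.2}$$

If $s=1$, the same duality argument applies, because

$$\int f|\nabla\phi|\le C\int\mathcal Mf\int_0^{v}\frac{dt}{\Lambda\lambda(t)}\,dx=\frac C\Lambda\int v^{m/p}\mathcal Mf .$$

If $s<1$, use $\|\delta_\xi(\mathbf 1_{E_t}*k_t)\|_p\le C\min\{1,|\xi|/(\Lambda\lambda(t))\}\,|E_t|^{1/p}$. With $\Theta(r)=\min\{r^{-s},r^{1-s}\}$, this gives

$$|\xi|^{-s}\|\delta_\xi\phi\|_p\le C\Lambda^{-s}\int_0^\infty\Theta\Big(\frac{|\xi|}{\Lambda\lambda(t)}\Big)\big(t^m|E_t|\big)^{1/p}\frac{dt}t .$$

Raise this to the power $p$ and integrate against $d\xi/|\xi|^N$. Since $\int_0^\infty\Theta(r)\,dr/r<\infty$, Jensen's inequality and Fubini's theorem give (4.2).

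Now (4.1), (4.2) and Hölder's inequality yield

$$\operatorname{Av}P_e\le C\Lambda^{-s}Y+o(Y). \tag{4.3}$$

**Step 2: the pressure inequality and the overshoot.** Put

$$w=\hat v-v\ge0,\qquad z=(w-\eta v)_+,\qquad b=\tfrac1p|D\hat v|^p-\tfrac1p|Dv|^p-J(Dv)\cdot Dw\ge0 .$$

By Lemma 4, $\mathcal N(w)+\mathcal N(z)\le CY$. Lemma 4(1) and (4.1) give

$$\int v^qw+\int b\,d\mu\le\Delta_e+o(Y). \tag{4.4}$$

In particular, $\int b\,d\mu\le C\tau Y+o(Y)$.

We claim that, pointwise,

$$c_\eta|Dz|^p+J(Dv)\cdot Dz\le C_\eta b . \tag{4.5}$$

By (F2), $Dz=\vartheta(Dw-\eta Dv)$. If $|Dw|\ge\frac\eta2|Dv|$, then strict convexity, homogeneity and compactness give $(|Dv|+|Dw|)^p\le C_\eta b$, and (4.5) follows. Otherwise

$$J(Dv)\cdot Dz\le-\tfrac\eta2\vartheta|Dv|^p,\qquad |Dz|^p\le2^p\vartheta|Dv|^p,$$

so the left side of (4.5) is nonpositive for $c_\eta=2^{-p-1}\eta$.

Since $z\ge0$, (4.1) gives $\langle\mathcal Lv,z\rangle\ge-o(Y)$. Integrating (4.5), we obtain

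$$\mathcal E(z)\le C_\eta\tau Y+o(Y). \tag{4.6}$$

**Step 3: the overshoot has small mass.** Split $Z_t$ as in Lemma 4(3), with $\ell=\Lambda\lambda(t)$. Then

$$\int_0^\infty t^q|Z_t''|\,dt\le4\tau P_e,\qquad\int_0^\infty t^q|Z_t|\,dt=\frac{\tau Y}m . \tag{4.7}$$

Let $a>0$. If $z(x)>a$, then $\hat v(x)>a$ and $v(x)<\hat v(x)/(1+\eta)$. So $x\in Z_t$ for all $t$ between $\hat v(x)/(1+\eta)$ and $\hat v(x)$. With $\gamma=\log(1+\eta)$, it follows that $\mathbf 1_{\{z>a\}}\le f_a+g_a$, where

$$f_a=\frac1\gamma\int_{a/2}^{\Lambda a}\mathbf 1_{Z_t'}\frac{dt}t,\qquad g_a=\frac1\gamma\int_{a/2}^{\Lambda a}\mathbf 1_{Z_t''}\frac{dt}t+\frac1\gamma\int_{\Lambda a}^\infty\mathbf 1_{Z_t}\frac{dt}t .$$

Tile $\mathbb R^N$ by cubes $Q$ of side $\lambda(a)/\Lambda$ with an edge parallel to $e$. By Lemma 4(3),

$$\frac1{|Q|}\int_Qf_a\le\frac{\tau\log(2\Lambda)}\gamma\big(1+4\cdot2^{1/\beta}\Lambda^2\big)\le\frac14,$$

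provided $\tau\le\tau_0(\eta,\Lambda)$, which we now assume.

If $\int_Qg_a\le|Q|/4$, then $z_a=\min\{(z-a)_+,a\}$ vanishes on half of $Q$. In that case (F1) gives

$$a^m|Q\cap\{z>2a\}|\le C\Lambda^{-sp}\mathcal E_Q(z_a).$$

For all other cubes, $|Q|\le4\int_Qg_a$. Summing over the cubes,

$$a^m|\{z>2a\}|\le C\Lambda^{-sp}\mathcal E(z_a)+4a^m\int g_a . \tag{4.8}$$

We have $|Dz_a|\le|Dz|$ and $\int_0^\infty|Dz_a|\,da/a=(\log2)|Dz|$. Hence $\int_0^\infty\mathcal E(z_a)\,da/a\le\mathcal E(z)$. Integrate (4.8) against $da/a$ and use (4.7) and (4.6):

$$\int z^m\le C\Lambda^{-sp}\mathcal E(z)+C_\eta\tau\big(P_e+\Lambda^{-m}Y\big)\le C_\eta\tau\big(P_e+\Lambda^{-s}Y\big)+o(Y). \tag{4.9}$$

**Step 4: conclusion.** Where $\hat v>(1+2\eta)v$ we have $\hat v\le C_\eta z$. Therefore

$$\frac{\tau Y}m=\frac1m\int(\hat v^m-v^m)\le\int\hat v^qw\le(1+2\eta)^q\int v^qw+C_\eta\int z^m .$$

By (4.4) and (4.9),

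$$\frac{\tau Y}m\le(1+2\eta)^q\Delta_e+C_\eta\tau\big(P_e+\Lambda^{-s}Y\big)+o(Y).$$

Average over $e$, using Lemma 4(2) and (4.3). Divide by $\tau Y$ and let $j\to\infty$:

$$\frac1m\le(1+2\eta)^q\Big(\frac{N-sp}{Np}+C\tau\Big)+C_\eta\Lambda^{-s}.$$

Let $\tau\to0$, then $\Lambda\to\infty$, then $\eta\to0$. We get $1/m\le(N-sp)/(Np)$, which contradicts $m<p^*$. ∎

## 5. Proof of Theorem 1

Let $u$ be a weak solution of $\mathcal Lu=u^q+g$ in $B_2$. Put

$$F(r)=\mathcal E_{B_r}(u)+\int_{B_r}u^m,\qquad \|g\|=\|g\|_{L^{m'}(B_2)},\qquad T=T(u).$$

We shall prove

$$F(1)\le C\big(1+\|g\|^{m'}\big). \tag{5.1}$$

Applying (5.1) to $R^\beta u(Rx)$ gives (1.1). When $g=0$, letting $R\to\infty$ gives $u=0$.

**Positivity controls the tail.** Let $s<1$. Test the equation with a fixed $0\le\zeta\in C_c^\infty(B_{1/2})$ of integral one. For $a,b\ge0$ we have $J(a-b)\le Ca^{p-1}-cb^{p-1}$. Hence

$$-C\|g\|\le\langle\mathcal Lu,\zeta\rangle\le CF(1)^{1/p'}+C\int_{B_1}u^{p-1}-c\int_{B_1^c}u^{p-1}\omega .$$

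It follows that

$$T\le C\|g\|+C(1+F(1))^{1/p'}. \tag{5.2}$$

**Localization.** Let $1\le r<\rho\le3/2$ and $\delta=\rho-r$. Take smooth cutoffs $0\le\chi,\psi\le1$, with gradients at most $C/\delta$, such that:

- $\chi=1$ on $B_r$, and $\chi$ is supported in $B_{r+\delta/4}$;
- $\psi=1$ on $B_{r+\delta/2}$, and $\psi$ is supported in $B_{r+3\delta/4}$.

Put $v=\psi u$, $X=\mathcal N(v)$ and $X'=X-F(r)$. Thus $X'$ is the part of $\mathcal N(v)$ that does not come from $B_r$ (or $B_r\times B_r$). The product rule gives

$$0\le X'\le C\big(F(\rho)-F(r)\big)+C_\delta\int_{B_\rho}u^p\le C\big(F(\rho)-F(r)\big)+C_\delta F(\rho)^{p/m}. \tag{5.3}$$

By Proposition 5 there is $\phi$ with $\mathcal N(\phi)\le CX$ and $X\le\langle\mathcal Lv-v^q,\phi\rangle$. We split $\phi=\chi\phi+(1-\chi)\phi$.

Since $v=u$ on $B_{r+\delta/2}$,

$$\langle\mathcal Lv-v^q,\chi\phi\rangle=\int g\chi\phi+\langle\mathcal Lv-\mathcal Lu,\chi\phi\rangle.$$

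The last term vanishes if $s=1$. If $s<1$, it involves only pairs of points at distance at least $\delta/4$, and is at most $C_\delta\int(u^{p-1}+T)|\chi\phi|$. By (5.2) and Hölder's inequality,

$$\langle\mathcal Lv-v^q,\chi\phi\rangle\le C_\delta\big(\|g\|+(1+F(\rho))^{1/p'}\big)X^{1/m}. \tag{5.4}$$

The function $(1-\chi)\phi$ vanishes on $B_r$, and

$$\mathcal E((1-\chi)\phi)\le C\mathcal E(\phi)+C_\delta\int_{B_2}|\phi|^p\le CX+C_\delta X^{p/m}\le CX+C_\delta .$$

Hölder's and Young's inequalities therefore give

$$\langle\mathcal Lv-v^q,(1-\chi)\phi\rangle\le (X')^{1/p'}(CX+C_\delta)^{1/p}+C(X')^{1/m'}X^{1/m}\le\tfrac14X+CX'+C_\delta . \tag{5.5}$$

Put $\alpha=\max\{p/m,m'/p'\}<1$. Combining (5.3)–(5.5) and using Young's inequality in (5.4),

$$F(r)\le X\le C_0\big(F(\rho)-F(r)\big)+C_\delta\big(\|g\|^{m'}+(1+F(\rho))^\alpha\big),$$

where $C_0$ does not depend on $\delta$. Add $C_0F(r)$ to both sides and apply Young's inequality once more:

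$$F(r)\le\frac{C_0+1/2}{C_0+1}F(\rho)+C_\delta\big(1+\|g\|^{m'}\big).$$

Now (F3) gives (5.1). ∎

## 6. The energy flux

From now on $q>1$, so $m'<2$. To localize the energy inequality for (P), we need an $L^2$ bound on the flux. For a ball $B$, put

$$G_B(x)=|\nabla u(x)|^{p-1}\quad(s=1),\qquad G_B(x)=\int_B\frac{|u(x)-u(y)|^{p-1}}{|x-y|^{N+sp-1}}\,dy\quad(s<1).$$

By Hölder's inequality,

$$\|G_B\|_{L^r(B)}\le C(B,r)\,\|u\|_{W^{s,r(p-1)}(B)}^{p-1}\qquad(r\ge p'). \tag{6.1}$$

Let $\zeta\in C_c^\infty(B)$. Put $\bar\zeta=\zeta$ if $s=1$, and $\bar\zeta=\frac12(\zeta(x)+\zeta(y))$ if $s<1$. For $\phi\in W^{s,p}(B)$, the product rule gives

$$\langle\mathcal Lu,\zeta\phi\rangle=\int_B\bar\zeta\,J(Du)\cdot D\phi\,d\mu+\int_BH\phi\,dx,\qquad |H|\le C(B,\zeta)\big(G_B+u^{p-1}+T\big). \tag{6.2}$$

Here $H=J(\nabla u)\cdot\nabla\zeta$ if $s=1$. If $s<1$,

$$H(x)=\int_BJ(Du)\,D\zeta\,K(x-y)\,dy+2\zeta(x)\int_{B^c}J(Du)\,K(x-y)\,dy.$$

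For $p\le2$ the energy already controls $G_B$ in $L^2$. For $p>2$ we use difference quotients, in the spirit of [BLS].

**Lemma 6.** *Let $p>2$. Let $u$ be a locally bounded weak solution of $\mathcal Lu=u^q+g$ in $B_2$, with $\|g\|_{L^2(B_2)}\le1$. Then*

$$\int_{B_{1/2}}\big(u^{2q}+G_{B_{1/2}}^2\big)\le C.$$

*Proof.* Call a local norm *controlled* if, on each ball $B\Subset B_1$, it is bounded independently of $u$ and $g$. By (5.1) and (5.2), the $W^{s,p}$ norm is controlled and $T\le C$.

Let $B'\Subset B\Subset B_1$. Let $\tilde u$ be either $0$ or $u(\cdot+\xi)$ with $|\xi|$ small. For $\gamma\ge1$ put

$$w=u-\tilde u,\qquad \phi=|w|^{\gamma-1}w,\qquad W=|w|^{(\gamma-1)/p}w.$$

Since $p>2$, we have $(J(a)-J(b))\cdot(a-b)\ge c|a-b|^p$. It follows that

$$(J(Du)-J(D\tilde u))\cdot D\phi\ge c_\gamma|DW|^p.$$

For $s<1$ this also uses $|Dw|^{p-1}|D\phi|\ge c_\gamma|DW|^p$, which is Hölder's inequality on the interval between $w(x)$ and $w(y)$.

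Subtract the identities (6.2) for $u$ and $\tilde u$, with $\zeta\ge0$ and $\zeta=1$ on $B'$. This gives

$$\mathcal E_{B'}(W)\le C(B,B',\gamma)\int_B(f+\tilde f)|w|^\gamma,\qquad f=1+|g|+u^q+G_B, \tag{6.3}$$

where $\tilde f$ is the corresponding function for $\tilde u$.

Suppose the $W^{s,n}$ norm is controlled, where $n=r(p-1)$ and $p'\le r\le2$. This holds for $r=p'$. By (6.1), $G_B$ is controlled in $L^r$. We draw two conclusions.

*The $L^{qr}$ norm of $u$ is controlled.* Suppose the $L^k$ norm is controlled, with $m\le k\le qr$. Then $f$ is controlled in $L^{k/q}$. Apply (6.3) with $\tilde u=0$ and $\gamma=k-q$. It controls $u^{(k-m+p)/p}$ in $W^{s,p}$, hence $u$ in $L^{\kappa(k-m+p)}$. Since $\kappa(k-m+p)\ge k+(\kappa p-m)$, finitely many steps lead from $k=m$ to $k=qr$.

*The $W^{s,n_1}$ norm is controlled for $n\le n_1\le n(1+s/N)$.* We now know that $f$ and $\tilde f$ are controlled in $L^r$. Apply (6.3) with $\tilde u=u(\cdot+\xi)$ and $\gamma=n-p+1=n/r'$. Then $|W|=|w|^{n/p}$ and $\|w\|_{L^n(B)}\le C|\xi|^s$, so $\|W\|_{W^{s,p}(B')}^p\le C|\xi|^{s\gamma}$. For $B''\Subset B'$, (F1) gives

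$$\int_{B''}|\delta_\xi^2u|^n\le C\int_{B''}|\delta_\xi W|^p\le C|\xi|^{sp+s\gamma}=C|\xi|^{sn+s}.$$

Multiplying $u$ by a smooth cutoff adds terms of order $|\xi|^{1+s}$ to the $L^n$ norm of the second difference. So (F5) applies with $\sigma=s+s/n$, and proves the claim.

After finitely many repetitions we reach $r=2$. The first conclusion and (6.1) then prove the lemma. ∎

**Lemma 7.** *Let $1<p<\infty$. There is $\theta\in(0,1)$ such that every locally bounded weak solution of $\mathcal Lu=u^q+g$ in $B_3$ satisfies*

$$F(1)+\int_{B_1}\big(G_{B_1}^2+u^{2p-2}\big)\le C\,\Gamma^\theta,\qquad \Gamma=1+\int_{B_3}g^2 .$$

*Proof.* By (5.1), $F(1)\le C\Gamma^{m'/2}$. If $p\le2$, then (6.1) with $r=p'\ge2$ bounds the integral by $C(1+F(1))$, and we are done.

Let $p>2$. Note that $2\beta q>\beta m>N$. As in Shen [Sh], introduce a variable scale

$$\ell(x)=\max\Big\{\ell\in(0,1]:\ \ell^{2\beta q-N}\int_{B_\ell(x)}g^2\le1\Big\},\qquad h(x)=\ell(x)^{-\beta},\qquad x\in B_2 .$$

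By inclusion of balls, $\ell$ is $1$-Lipschitz.

If $\ell(x)<\lambda\le1$, then $\int_{B_\lambda(x)}g^2>\lambda^{N-2\beta q}$. By Chebyshev's inequality and Fubini's theorem, $|\{\ell<\lambda\}|\le C\lambda^{2\beta q}\Gamma$. Thus $|\{h>a\}|\le C\min\{1,\Gamma a^{-2q}\}$ for all $a>0$. With $q_1=q-s/\beta\in(p-1,q)$, integration in $a$ gives

$$\int_{B_2}h^{2q_1}\le C\,\Gamma^{q_1/q}. \tag{6.4}$$

By Vitali's lemma, cover $B_1$ by balls $B^i=B_{\ell(x_i)/8}(x_i)$, with $x_i\in B_1$, such that the balls $\frac15B^i$ are disjoint. On $B^i$, $h$ is comparable to $h(x_i)$.

Apply Lemma 6 to $\lambda^\beta u(x_i+\lambda\,\cdot)$ with $\lambda=\ell(x_i)/2$. It shows that the mean of $u^{2q}$ over $2B^i$ is at most $Ch(x_i)^{2q}$. It also shows that the mean of $G_{2B^i}^2$ is at most $C\ell(x_i)^2h(x_i)^{2q}$. Since $\ell h^q\le\ell^sh^q=h^{q_1}$, we get

$$\sum_i\int_{B^i}\big(u^{2q_1}+G_{2B^i}^2\big)\le C\sum_i\int_{\frac15B^i}h^{2q_1}\le C\,\Gamma^{q_1/q}. \tag{6.5}$$

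This finishes the proof if $s=1$.

Let $s<1$ and $x\in B^i\cap B_1$. Every $y\notin2B^i$ satisfies $|x-y|\ge c\,\ell(x)$, and $\ell^{-s(p-1)}=h^{q_1-p+1}$. Hence

$$G_{B_1}(x)\le G_{2B^i}(x)+Ch(x)^{q_1-p+1}U(x),\qquad U(x)=u(x)^{p-1}+\int_{B_1}\frac{u(y)^{p-1}\,dy}{|x-y|^{N-1+s}} .$$

The kernel in $U$ is locally integrable. Young's inequalities for products and for convolutions give

$$\int_{B_1}\big(h^{q_1-p+1}U\big)^2\le\int_{B_1}\big(h^{2q_1}+U^{2q_1/(p-1)}\big)\le C\int_{B_1}\big(h^{2q_1}+u^{2q_1}\big).$$

Now apply (6.4) and (6.5). ∎

## 7. The parabolic theorems

Write $Q_r=B_r\times(-r,r)$, $\mathcal D(r)=\iint_{Q_r}u_t^2$ and $T(t)=T(u(t))$.

**Proposition 8.** *Every strong solution of (P) in $\mathbb R^N\times(-5,5)$ satisfies $\mathcal D(3)\le C$.*

*Proof.* **Step 1: the local energy inequality.** Fix nonnegative cutoffs $\zeta\in C_c^\infty(B_1)$ and $\eta\in C_c^\infty(-1,1)$ with $\zeta\eta=1$ on $Q_{1/2}$. Put

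$$\Phi(t)=\frac1p\int_{B_1}\bar\zeta\,|Du(t)|^p\,d\mu,\qquad k=\zeta(u^q-u_t)-H,$$

with $H$ as in (6.2). By Lemma 7 with $g=-u_t$, we have $\Phi\in L^1(-1,1)$ and $k\in L^2(Q_1)$. Convexity and (6.2) give, for a.e. $t$,

$$\Phi(t-\varepsilon)-\Phi(t)\ge\int_{B_1}k(t)\,\big(u(t-\varepsilon)-u(t)\big)\,dx .$$

Multiply by $\eta(t)/\varepsilon$, integrate in $t$, and let $\varepsilon\downarrow0$. We obtain $\int\eta'\Phi\ge-\iint\eta ku_t$, that is,

$$\iint\eta\zeta u_t^2\le\int\eta'\Phi-\frac1m\iint\eta'\zeta u^m-\iint_{Q_1}\eta Hu_t .$$

Apply Lemma 7 at each time, then Jensen's inequality in $t$:

$$\mathcal D(1/2)\le C\big(1+\mathcal D(3)\big)^{(1+\theta)/2}+C\|T\|_{L^2(-1,1)}\mathcal D(3)^{1/2}. \tag{7.1}$$

**Step 2: iteration.** Let $3\le r<\rho\le4$ and $\delta=\rho-r$. Let $\lambda$ be the largest number with $5\lambda\le\delta$ and $5\lambda^{\beta(q-1)}\le\delta$. Apply (7.1) to the rescalings (2.1) centred at points of $Q_r$. Their tails are at most $C_\delta T$, and $C_\delta$ rescaled copies of $Q_{1/2}$ cover $Q_r$. Summing and using Young's inequality,

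$$\mathcal D(r)\le\tfrac12\mathcal D(\rho)+C_\delta\Big(1+\int_{-\rho}^\rho T^2\Big).$$

By (F3), applied on $[r,\rho]$,

$$\mathcal D(r)\le C_\delta\Big(1+\int_{-\rho}^\rho T^2\Big). \tag{7.2}$$

If $s=1$, this completes the proof.

**Step 3: removing the tail.** Let $s<1$. Put $b(y,t)=\int_{B_1(y)}u(x,t)^{p-1}dx$. The tail $T_y(t)$ of $u(\cdot+y,t)$ is comparable to $\int b(x,t)\,\omega(x-y)\,dx$. Lemma 7 and (7.2), applied to $u(\cdot+y,\cdot)$, give

$$\int_{-r}^rb(y,t)^2\,dt\le C_\delta\Big(1+\int_{-\rho}^\rho T_y^2\,dt\Big)^\theta. \tag{7.3}$$

By dominated convergence, there is $R\ge1$ such that $S(t)=\int_{|x|>R}b\,\omega\,dx$ satisfies $\int_{-4}^4S^2\le1$. The radius $R$ depends on $u$, but no constant below depends on $R$. Put

$$\Psi(\rho)=\int_{-\rho}^\rho\int_{B_{\rho R}}b^2\omega\,dx\,dt<\infty .$$

If $|y|<rR$ and $|x|\ge\rho R$, then $|x-y|\ge\delta|x|/4$. So for $|y|<rR$, the Cauchy–Schwarz inequality gives

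$$T_y^2\le C\int_{B_{\rho R}}b(x,t)^2\omega(x-y)\,dx+C_\delta S^2 .$$

Multiply (7.3) by $\omega(y)$ and integrate over $B_{rR}$. Jensen's inequality and the bound $\omega*\omega\le C\omega$ yield

$$\Psi(r)\le C_\delta(1+\Psi(\rho))^\theta\le\tfrac12\Psi(\rho)+C_\delta .$$

By (F3), $\Psi(7/2)\le C$. Hence $\int_{-7/2}^{7/2}T^2\le C\Psi(7/2)+C\le C$, and (7.2) gives $\mathcal D(3)\le C$. ∎

**Proof of Theorem 2.** Apply Proposition 8 to $u_\lambda$. This gives

$$\int_{|t|<3\lambda^{\beta(q-1)}}\int_{B_{3\lambda}}u_t^2\,dx\,dt\le C\lambda^{-\nu}. \tag{7.4}$$

Letting $\lambda\to\infty$ shows that $u_t=0$. Theorem 1 then gives $u=0$. ∎

**Proof of Theorem 3.** **Step 1: long-lived solutions are small.** Suppose $u$ is a strong solution for $|t|<\Lambda$, where $\Lambda=5\lambda^{\beta(q-1)}$. For $1\le R\le\lambda$, (1.1) and (7.4) give

$$\iint_{Q_1}u^m\le CR^{-\nu}+C(R)\lambda^{-\nu m'/2}.$$

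Choosing first $R$ and then $\lambda$ large, we obtain

$$\iint_{Q_1}u^m\le\varepsilon(\Lambda), \tag{7.5}$$

where $\varepsilon(\Lambda)$ does not depend on $u$ and tends to $0$ as $\Lambda\to\infty$.

**Step 2: a pointwise bound.** Suppose in addition that $u\le M_0:=2^{1/(q-1)}$ for $|t|\le1$. We claim that $\|u(0)\|_\infty\le1/2$ if $\Lambda$ is a large enough universal constant.

We use De Giorgi's iteration with a barrier, as in [CV]. For $|t|\le1$ put

$$\varphi=M_0\min\{1,|x|^2+t^2\},\qquad w_j=\big(u-\varphi-\tfrac12+2^{-j-2}\big)_+,\qquad a_j=|\{w_j>0\}| .$$

Each $w_j$ has compact support in $Q_1$. By (F2) and Young's inequality,

$$J(Du)\cdot Dw_j\ge c|Dw_j|^p-C\vartheta|D\varphi|^p .$$

Since $\varphi$ is bounded and Lipschitz, $\int\vartheta|D\varphi|^p\,d\mu\le C|\{w_j(t)>0\}|$. Also $w_j$, $u^q$ and $\varphi_t$ are bounded. Testing (P) with $w_j$ therefore gives

$$\sup_t\int w_j^2\,dx+\int_{-1}^1\mathcal E(w_j)\,dt\le Ca_j .$$

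Let $\sigma=1-1/\kappa$. By the Hölder and Sobolev inequalities,

$$\iint w_j^{p+2\sigma}\le\int_{-1}^1\|w_j\|_{\kappa p}^p\|w_j\|_2^{2\sigma}\,dt\le Ca_j^{1+\sigma}.$$

Since $w_j>2^{-j-3}$ where $w_{j+1}>0$, we get $a_{j+1}\le C^{j+1}a_j^{1+\sigma}$. By (7.5), $a_0\le4^m\varepsilon(\Lambda)$. So $a_j\to0$ if $\Lambda$ is large, and then $u\le\frac12+\varphi$. Applying this to the spatial translates of $u$ proves the claim. Fix such a $\Lambda$.

**Step 3: doubling**, as in [PQS]. Let $u$ be as in Theorem 3, and put $d(t)=\|u(t)\|_\infty^{1-q}$. Suppose that some $t_0$ satisfies

$$\min\{t_0-t_1,\ t_2-t_0\}>(\Lambda+2)\,d(t_0).$$

Starting from $t=t_0$, replace $t$ by $t'$ whenever there is a $t'$ with $|t'-t|\le d(t)$ and $d(t')<d(t)/2$. These times stay within $2d(t_0)$ of $t_0$, where $d$ is bounded below. So the process stops at some time $t_*$.

Rescale by (2.1) about $t_*$, with $\lambda^\beta=1/\|u(t_*)\|_\infty$. The rescaled solution exists for $|t|<\Lambda$, is at most $M_0$ for $|t|\le1$, and has supremum $1$ at time $0$. This contradicts Step 2.

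Hence $\min\{t-t_1,t_2-t\}\le(\Lambda+2)\|u(t)\|_\infty^{1-q}$ for every $t$, which is the asserted estimate. ∎
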